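\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Gr}{\operatorname{Gr}_2}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Homological Stability with Optimal Slope for Subsurfaces with Tangential Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be any manifold with boundary of dimension at least five, and let $\theta\colon B\to\Gr(TM)$ be a tangential structure. We prove that spaces of subsurfaces of $M$ with $\theta$-structure satisfy integral homological stability with the optimal slope $2/3$, provided that $\pi_1(B)$ is virtually solvable of finite rank. If $\pi_1(B)$ is finitely generated and residually finite, this condition is necessary even for stability in degree zero. As special cases we obtain the slope $2/3$ for framed and $r$-spin mapping class groups, and for stabilizers of homomorphisms from a surface group to a finite or polycyclic group.
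\end{abstract}
\maketitle

\section{Introduction}
Homological stability asks whether the homology of a sequence of spaces becomes constant in each degree, and how fast. Harer \cite{Har} showed that this happens for moduli spaces of surfaces as the genus $g$ grows. By work of Boldsen \cite{Bol} and Randal-Williams \cite{RW16} it happens in degrees up to $2g/3$ minus a constant, and the \emph{slope} $2/3$ cannot be improved (see \cite{HVW}).

For surfaces with extra structure the known slopes are smaller. Randal-Williams \cite{RW14} obtained $1/3$ for framings and $r$-spin structures, and $2/5$ for spin structures. Sierra \cite{Sie} raised the last to $1/2$, and to $2/3$ after inverting $2$. For surfaces with a homomorphism from their fundamental group to a group $G$, Putman \cite{Put} obtained $1/(|G|+2)$ if $G$ is finite and $1/(\operatorname{rk}G+2)$ if $G$ is finitely generated abelian.

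Cantero and Randal-Williams \cite{CRW} proved stability for surfaces embedded in a simply-connected manifold of dimension at least five, and Kastenholz \cite{K} added tangential structures. His theorem assumes that the manifold and a part of its boundary are simply-connected, and that path components stabilize. Its slope depends on the genus at which they do, and is $2/3$ when the fiber of the tangential structure is simply-connected. We remove these assumptions and obtain the slope $2/3$ throughout.

\subsection*{Subsurfaces with Tangential Structure}
Let $M$ be a compact connected smooth manifold of dimension $d\geq5$ with non-empty boundary. Let $\theta\colon B\to\Gr(TM)$ be a Hurewicz fibration over the bundle of oriented $2$-planes, with $B$ path-connected, and put $G=\pi_1(B)$. A $\theta$-structure on an oriented subsurface is a lift of its Gauss map to $B$. We write $\E_g(M;\delta)$ for the space of connected $\theta$-subsurfaces of genus $g$ with boundary condition $\delta$.

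A \emph{stabilization map} glues on a $\theta$-cobordism in $\partial M\times[0,1]$, all of whose components meet the incoming boundary. Up to homotopy it is a composite of \emph{bands} and \emph{discs}, that is, of cobordisms whose height function has one critical point, of index $1$ or $2$ respectively \cite[\S3]{K}. We call a map \emph{homologically $m$-connected} if its relative integral homology vanishes in degrees $\leq m$.

\begin{theorem}\label{A}
If $B$ is simply-connected, then every stabilization map out of $\E_g(M;\delta)$ is homologically $\frac{2g-5}{3}$-connected.
\end{theorem}

The assumptions of \cite{K} force $B$ to be simply-connected (Remark~\ref{source}), so this covers every structure treated there. It also covers framings of the normal bundle in a simply-connected manifold, a case left open in \cite{K}. For simply-connected fibers the additive constant of \cite{K} is better than ours.

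\subsection*{Non-trivial Fundamental Groups}
If $G\neq1$, a band can enlarge the image of the fundamental group in $G$, and it can miss components of its target. For a path $\alpha$ in $B$ with ends on $\delta$, let $\E_g(M;\delta)^\alpha$ be the union of the components consisting of surfaces $W$ such that $\alpha$ is homotopic in $B$, relative to its ends, to a path in $W$. A band with core $\alpha$ and cocore $\alpha^*$ induces a map
\begin{equation}\label{band}
\E_g(M;\delta)^{\alpha}\longrightarrow\E_{g'}(M;\delta')^{\alpha^*},\qquad g'\in\{g,g+1\}.
\end{equation}
A \emph{trivial handle} is the connected sum of a cylinder with a small unknotted torus, with a $\theta$-structure for which the loops in the torus are trivial in $G$. It is a composite of two bands. The conditions on the core of the first and on the cocore of the second are vacuous, and the two remaining conditions coincide. So results about \eqref{band} apply to the map $\E_g(M;\delta)\to\E_{g+1}(M;\delta')$ which adds a trivial handle, with no restriction on components.

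A group has \emph{finite rank} if there is a bound on the number of generators of its finitely generated subgroups.

\begin{theorem}\label{B}
Let $G$ be virtually solvable of finite rank, for instance finite or polycyclic. There is a constant $c$, depending only on $G$, such that every map \eqref{band} is homologically $\frac{2g-c}{3}$-connected.
\end{theorem}

For an arbitrary group, let $h(G)$ be the least $h\geq1$ such that every homomorphism $\pi_1(\Sigma_{h,1})\to G$ is trivial on some embedded one-holed torus. Put $h(G)=\infty$ if there is no such $h$.

\begin{theorem}\label{C}
\begin{enumerate}[(i)]
\item If $h=h(G)<\infty$, then every map \eqref{band} is homologically $\frac{g-c}{h+1}$-connected, where $c$ depends only on $h$.
\item Suppose that for some $M$ and $\theta$ there is a $g_0$ such that adding a trivial handle is surjective on $\pi_0$ for all $g\geq g_0$ and all boundary conditions. Then $G$ has finite rank. If moreover $M=D^d$ and $B=\Gr(TM)\times BG$, then $h(G)<\infty$.
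\end{enumerate}
\end{theorem}

Thus $h(G)<\infty$ characterizes the groups for which stability holds for all $M$ and $\theta$, uniformly in $\delta$. A finitely generated residually finite group of finite rank is virtually solvable \cite{LM}. Hence for finitely generated residually finite $G$, and any given $M$ and $\theta$, there is a dichotomy: either stability holds with slope $2/3$, or there is no uniform stability even in degree zero. We do not know whether $h(G)<\infty$ gives the slope $2/3$ for all groups, and we make no claim that the additive constants are optimal.

The constants do not depend on $M$. Taking $M=D^d$ and letting $d\to\infty$ gives the same theorems for the moduli spaces of abstract $\theta$-surfaces of \cite{RW16}. In particular the slope is optimal, and we get the following.

\begin{corollary}
The stabilization maps of framed and $r$-spin mapping class groups are homologically $\frac{2g-5}3$-connected. For $G$ as in Theorem~\ref{B} and $\mu\colon\pi_1(\Sigma_{g,1})\to G$, the map from the stabilizer of $\mu$ in the mapping class group to the stabilizer of its trivial extension to $\Sigma_{g+1,1}$ is homologically $\frac{2g-c}{3}$-connected.
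\end{corollary}

\subsection*{Overview}
We resolve the space of subsurfaces by arcs with half-discs, following \cite{CRW,K}, and use the relative spectral sequence of \cite{RW16}. Our arcs are the disordered arcs of Harr, Vistrup and Wahl \cite{HVW}, and they all carry the same label in a central extension of $G$. Sections~\ref{s:spaces} to~\ref{s:cap} reduce stability to the connectivity of the complex of such arcs. The main work is to show that prescribing the label costs nothing in the slope. Section~\ref{s:wind} does this for winding numbers and Section~\ref{s:groups} for $G$. Section~\ref{s:nec} shows that the hypotheses are needed.

\section{Spaces of Subsurfaces and Stabilization Maps}\label{s:spaces}
We use the topologies of \cite[\S2]{CRW} and \cite[\S2]{K}, and we suppress collars and corners. Two standard facts are used throughout. Restricting to an embedded piece, or forgetting embedded data, is a Serre fibration, by isotopy extension and homotopy lifting. The space of embeddings of disjoint half-balls in $M$ which are fixed on their flat faces in $\partial M$ is weakly contractible, by uniqueness of collars.

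\subsection{Labelled Surfaces}
Let $F$ be the fiber of $\theta$ and $SB\to B$ the circle bundle of the tautological plane bundle. Put $\Gamma=\pi_1(SB)$. The class $z\in\Gamma$ of a fiber is central, and $\Gamma/\langle z\rangle=G$.

A \emph{labelled surface} is a compact connected oriented surface $W$ with two disjoint boundary intervals $I_0,I_1$ and a functor from the fundamental groupoid of its unit tangent bundle to $\Gamma$. The functor must send each fiber to $z$, and be trivial along the inward normals of $I_0$ and the outward normals of $I_1$. A $\theta$-surface is labelled by its lift to $SB$.

Unless stated otherwise, \emph{arcs} run from $I_0$ to $I_1$, and their ends may slide. Each arc has a label in $\Gamma$. Modulo $z$, labels are defined for all paths in $W$. Let $H(W)\leq G$ be the image of $\pi_1(W,I_0)$. Let $L(W)\subset\Gamma$ be the set of labels of immersed paths from $I_0$ to $I_1$, which is a coset of the preimage of $H(W)$. Put
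\[n(W)=2g(W)+\nu(W),\]
where $\nu(W)\in\{1,2\}$ is the number of boundary circles meeting $I_0\cup I_1$.

A \emph{system} $\tau$ is a finite set of disjoint arcs or curves up to isotopy, and $W_\tau$ denotes $W$ cut along it. The system is \emph{nonseparating} if $W_\tau$ is connected. It is \emph{full} if in addition every path in $W$ with ends in $W_\tau$ has the same label in $G$ as a path in $W_\tau$ with those ends; equivalently, $H(W_\tau)=H(W)$. Rerouting paths shows:
\begin{equation}\label{full}
\text{a system which is full in a connected subsurface of $W$ is full in $W$.}
\end{equation}

Orient $I_0$ and $I_1$ as parts of $\partial W$. A system of arcs is \emph{disordered} if its arcs occur in the same order along both intervals. For $\emptyset\neq S\subset L(W)$ let $Y^S(W)$ be the simplicial complex of full systems of arcs with labels in $S$, and let $D^S(W)$ be the subcomplex of disordered systems. We write $Y^e$ and $D^e$ if $S=\{e\}$. A cut surface is marked by the first pieces of $I_0,I_1$, or by the last pieces when we say so. Cutting along a full system does not change $L(W)$.

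We use three known connectivity results.
\begin{itemize}
\item[(H)] Let $\Delta_0,\Delta_1$ be non-empty disjoint families of boundary intervals, which together meet $b$ boundary circles. The complex of nonseparating systems of arcs from $\Delta_0$ to $\Delta_1$ is $(2g+b-3)$-connected (\cite{Har}, \cite[Theorem 4.8]{Wah}).
\item[(D)] The complex $D(W)$ of nonseparating disordered systems is $k$-connected if $n(W)\geq3k+5$ \cite[Theorem C]{HVW}.
\item[(T)] The complex of systems of \emph{tethers}, meaning arcs from a given boundary interval to distinct members of a given set of $v$ other boundary circles, is $(v-2)$-connected \cite[Proposition 7.2]{HW}.
\end{itemize}

\begin{lemma}\label{cut}
Cutting along a nonseparating system of $p+1$ arcs lowers $n$ by at most $2p+1$, and by exactly $p+1$ if the system is disordered.
\end{lemma}
\begin{proof}
The sum of $2g$ and the number of boundary circles drops by $p+1$. Each new circle contains one of the $p+2$ pieces of $I_0$. The circles through the first and the last piece meet the new marked intervals, so at most $p$ unmarked circles are created. In the disordered case apply this with $p=0$ repeatedly, starting with the last arc.
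\end{proof}

\subsection{Strips}\label{strips}
Fix a band. Call the target of \eqref{band} $X$, and from now on write $M$ and $\delta$ for its manifold and boundary condition. The cocore bounds a half-disc in the collar that meets the band only in the cocore. To see this, take the horizontal chords just above the critical point and flow them upwards. Choose a half-space chart around this half-disc, in which $\delta$ consists of two parallel lines $I_0,I_1$, both oriented by the first coordinate $t$, and in which the half-disc lies in $\{t=1\}$.

Translate the half-disc, and a thin neighborhood of the cocore in the band, to get half-discs $D_t$ and surfaces $\Sigma_t$. Give the $\Sigma_t$ a continuous family of $\theta$-structures, extending $\delta$ and agreeing with the given one for $t=1$. Let $H_{t,\epsilon}$ be the closed $\epsilon$-neighborhood of $D_t$, for small $\epsilon$.

A \emph{strip} consists of $t$, $\epsilon$, an embedding $f\colon H_{t,\epsilon}\to M$ which is the identity on the flat face, and a $\theta$-structure on $f(\Sigma_t\cap H_{t,\epsilon})$ extending $\delta$. We require it to lie in the path component of the \emph{standard} strips, for which $f$ is the inclusion and the structure is the chosen one. A surface \emph{contains} the strip if it meets the image of $f$ exactly in this $\theta$-surface. The \emph{arc} of the strip is then $f(D_t\cap\Sigma_t)$. All these arcs have the same label $e\in\Gamma$, and $X$ consists of the surfaces with $e\in L(W)$.

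Let $s$ be a standard strip with $t=1$. For disjoint strips $s_0,\dots,s_p$, let $X(s_0,\dots,s_p)\subset X$ consist of the surfaces which contain them and in which their arcs are full. Removing the half-balls leaves a manifold diffeomorphic to $M$, so this is a union of components of a space of subsurfaces of the same kind. In particular, \eqref{band} is weakly equivalent to the inclusion $X(s)\subset X$. The number $n=n(W)$ is constant on $X$, and equals $2g+2$ or $2g+3$.

\section{Connectivity Lemmas}
Being $(-1)$-connected means being non-empty, and lower connectivities are vacuous. An inclusion $U\subset Z$ is \emph{$k$-null} if $Z\neq\emptyset$ and the $k$-skeleton of $U$ contracts in $Z$.

Fix an integer $\Lambda\geq3$. A family of complexes indexed by labelled surfaces is \emph{$\Lambda$-good} if there is a constant $c$ such that the member for $W$ is $k$-connected whenever $n(W)\geq\Lambda k+c$. The slope $2/3$ corresponds to $\Lambda=3$.

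\begin{lemma}\label{hoco}
Let $\Phi$ be a functor from a poset $Q$ of finite height to spaces. If $\Phi(x)*Q_{>x}$ is $k$-connected for all $x$, then $\hocolim\Phi\to|Q|$ is $(k+1)$-connected.
\end{lemma}
\begin{proof}
Replace the spaces $\Phi(x)$ by points, working down from the maximal elements. Up to homotopy, the replacement at $x$ attaches a cone on $\Phi(x)*Q_{>x}$.
\end{proof}

\begin{lemma}\label{res}
Let $A$ and $U\subset Z$ be simplicial complexes. For the simplices $\tau$ of $A$ let $U_\tau\subset U$ and $U_\tau\subset U'_\tau\subset Z$ be subcomplexes, decreasing in $\tau$. Put $A_\sigma=\{\tau:\sigma\in U_\tau\}$. Then $U\subset Z$ is $k$-null provided that:
\begin{enumerate}[(a)]
\item $A$ is $k$-connected, and $A_\sigma$ is $(k-q-1)$-connected for each $q$-simplex $\sigma$ of $U$;
\item $U'_\tau$ is $(k-p)$-connected for each $p$-simplex $\tau$ with $p\geq1$;
\item $U'_a\subset Z$ is $k$-null for each vertex $a$.
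\end{enumerate}
The same holds for a poset $U$ and lower sets $U_\tau$, if in (a) we ask that $A_\sigma*U_{<\sigma}$ be $(k-1)$-connected.
\end{lemma}
\begin{proof}
The poset of pairs $(\tau,\sigma)$ with $\sigma\in U_\tau$ models both $\hocolim_\sigma A_\sigma$ and $\hocolim_\tau U_\tau$. By (a) and Lemma~\ref{hoco}, the $k$-skeleton of $U$ lifts to it up to homotopy. So the inclusion of this skeleton factors through $\hocolim U'_\tau\to Z$. By (c), this map extends when we cone off the $k$-skeleton of each $U'_a$. The enlarged homotopy colimit is $k$-connected by (a), (b) and Lemma~\ref{hoco}.
\end{proof}

We call this \emph{resolving $U$ by $A$}. Unless stated otherwise, $U'_\tau=U_\tau$ is the complex $U$ for the surface $W_\tau$, and $A_\sigma$ is the complex $A$ for $W_\sigma$. If both consist of arcs on the same intervals, those of $\tau$ come after those of $\sigma$, so that $W_\sigma$ is marked by the last pieces. Cutting along $q+1$ arcs or curves lowers $n$ by at most $2(q+1)$. Hence (a) holds whenever $A$ is $\Lambda$-good and $n\geq\Lambda k+c$ with $c$ large.

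\begin{lemma}\label{ret}
Let $U\subset Z$ be simplicial complexes and $T\to Z$ a map from a $k$-connected space. Suppose that each $q$-simplex $\sigma$ of $U$ has a $(k-q-1)$-connected subspace $T_\sigma\subset T$ mapping into the star of $\sigma$, and that $T_\sigma$ decreases in $\sigma$. Then $U\subset Z$ is $k$-null.
\end{lemma}
\begin{proof}
The projection $\hocolim T_\sigma\to U$ is $k$-connected. As a map to $Z$ it is linearly homotopic to the composite through $T$.
\end{proof}

\begin{lemma}\label{YD}
If $Y^S(W)$ is $k$-connected whenever $n(W)\geq\Lambda k+c$, in a class of pairs $(W,S)$ closed under cutting along full systems, then so is $D^S(W)$.
\end{lemma}
\begin{proof}
This is the argument of \cite{HVW}. Induct on $k$ and resolve $D^S$ by $Y^S$. Conditions (a) and (b) follow from Lemma~\ref{cut}, since $2p+1\leq\Lambda p$ for $p\geq1$. An arc $a$ is a cone point for $D^S(W_a)$, which gives (c).
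\end{proof}

For a disordered system $\sigma$, let $V(\sigma)$ be a regular neighborhood of $\sigma$ and of final segments of $I_0,I_1$ containing its ends. Then $n(V(\sigma))=|\sigma|$. The next statement lets us pass from these subsurfaces to $W$.

\begin{proposition}\label{base}
Suppose that $D^S$ is $\Lambda$-good, in a class closed under cutting along full systems. Let $Z(W)$ be a complex of full systems. For $\sigma\in D^S(W)$ let $Z_\sigma\subset Z(W)$ be subcomplexes, increasing in $\sigma$, such that:
\begin{enumerate}[(i)]
\item $Z_\sigma$ is $k$-connected if $|\sigma|\geq\Lambda k+c'$;
\item $Z_\sigma$ lies in the star of $\rho\in Z(W)$ whenever $\sigma\in D^S(W_\rho)$, where $W_\rho$ is marked by the last pieces.
\end{enumerate}
Then $Z(W)$ is $\Lambda$-good, with a constant depending only on $c'$ and that of $D^S$.
\end{proposition}
\begin{proof}
Let $c$ be the constant for $D^S$. The link of $\sigma$ is $k$-connected if $n-|\sigma|\geq\Lambda k+c$. This follows from Lemma~\ref{ret} with $T=D^S(W_\sigma)$ and $T_{\sigma'}=D^S(W_{\sigma\cup\sigma'})$. So the connectivity of $Z_\sigma*\operatorname{Lk}(\sigma)$ is at least $n/\Lambda$ minus a constant. By Lemma~\ref{hoco}, the spaces $T(W)=\hocolim_\sigma Z_\sigma$ form a $\Lambda$-good family. Now apply Lemma~\ref{ret} to $T(W)\to Z(W)$ with $T_\rho=T(W_\rho)$.
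\end{proof}

\section{A Resolution of the Space of Subsurfaces}\label{s:res}
In this section and the next we assume the following, for some $\Lambda\geq 3$ and $c$.
\begin{equation}\label{hyp}
D^e(W)\text{ is $k$-connected for all labelled $W$ with } e\in L(W)\text{ and }n(W)\geq\Lambda k+c.
\end{equation}
Let $K_p(X)$ be the space of surfaces $W\in X$ together with $p+1$ disjoint strips contained in $W$, with $-1<t_0<\dots<t_p<0$, whose arcs are full. Forgetting strips makes this an augmented semi-simplicial space. Define $K_\bullet(X(s))\subset K_\bullet(X)$ in the same way in the complement of $s$.

\begin{lemma}\label{exist}
An arc in $W$ with label $e$, whose ends have the same coordinate $t$, is the arc of a strip. The interior of its half-disc can be chosen to avoid finitely many given half-discs.
\end{lemma}
\begin{proof}
The arc is homotopic in $M$ to the standard one, so it bounds a half-disc with the flat side of $D_t$. As $d\geq5$, general position makes this half-disc embedded, with interior disjoint from $W$ and from the given half-discs. As $\pi_1(S^{d-3})=0$, it has a normal framing that matches the direction of $W$ along the arc with that of $\Sigma_t$. So it thickens to an embedding $f$ with $f^{-1}(W)=\Sigma_t\cap H_{t,\epsilon}$.

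Isotope $f$ to the inclusion. The transported $\theta$-structure differs from the standard one by some $u\in\pi_1(F)$, and $u$ maps to $1\in\Gamma$ because the label is $e$. The space $SB$ fibers over the bundle $V_2(TM)$ of $2$-frames with fiber $F$. Hence $u$ comes from $\pi_2(V_2(TM))$, and this group equals $\pi_2(M)$ since $d\geq5$. Changing the half-disc by the corresponding element of $\pi_2(M)$ makes $u$ trivial.
\end{proof}

\begin{proposition}\label{conn}
The augmentation $|K_\bullet(X)|\to X$ is $(k+1)$-connected if $n\geq\Lambda k+c$. The same holds for $X(s)$ if $n-1\geq\Lambda k+c$.
\end{proposition}
\begin{proof}
The second statement is the first one in the complement of $s$. The augmentation is a levelwise fibration, so by \cite[\S4]{CRW} it suffices to show that its fiber $K_\bullet(W)$ has $k$-connected realization. Shrinking $\epsilon$ shows that, up to levelwise weak equivalence, we may ask only that the half-discs $f(D_t)$ be disjoint.

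Choose an arc $a_y$ for each vertex $y$ of $D^e(W)$, so that every simplex is represented by disjoint arcs. For example, choose coordinates $t_y$ which increase with the order of the isotopy classes along $I_0$, and take hyperbolic geodesics. The space $K_p(W)$ fibers over the space of systems of arcs, whose components are contractible \cite{Gra}. So we may replace $K_\bullet(W)$ by the subspace $K'_\bullet$ of simplices whose arcs are among the $a_y$.

For $\sigma\in K'_p$ with $p\geq-1$, let $N(\sigma)$ be the \emph{discrete} complex of those $\tau$ for which $(\tau,\sigma)$ is a simplex. We claim that $N(\sigma)$ is $(k-p-1)$-connected. Let $U$ be a finite subcomplex. By Lemma~\ref{exist} we can choose, one after the other, strips over all vertices of $D^e(W_\sigma)$ whose half-discs have interiors avoiding those of $\sigma$, those of $U$ and all earlier ones. This defines a map $D^e(W_\sigma)\to N(\sigma)$ which takes $D^e(W_{\tau\cup\sigma})$ into the star of $\tau$ for $\tau\in U$. The claim follows from Lemma~\ref{ret} and \eqref{hyp}.

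We finish by the discretization argument of \cite{GRW}. The pairs $(\tau,\sigma)$ with $\tau\in N(\sigma)$ form a bi-semi-simplicial space. The condition on $\sigma$ is open, so realizing in $\tau$ gives a Serre microfibration over $K'_p$ \cite[Proposition 2.8]{GRW}. A microfibration with $m$-connected fibers has $m$-connected homotopy fibers \cite[Proposition 2.6]{GRW}. Thus the map from the total realization to $|K'_\bullet|$ is $k$-connected. It is linearly homotopic to a map through $N(\emptyset)$, which is $k$-connected.
\end{proof}

\section{Proving Homological Stability}
The following lemma takes the place of the $k$-triviality condition of \cite{RW16,K}.

\begin{lemma}\label{triv}
Let $s'$ be a standard strip before $s$. On homology:
\begin{enumerate}[(i)]
\item $X(s')\to X$ and $X(s)\to X$ have the same image;
\item $X(s',s)\to X(s')$ and $X(s',s)\to X(s)$ have the same kernel.
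\end{enumerate}
\end{lemma}
\begin{proof}
The space of surfaces in $X$ containing a strip with full arc fibers over the space of strips. The spaces $X(s')$ and $X(s)$ are two of its fibers, and translation gives a path of strips from $s'$ to $s$. This proves (i).

Let $\mathbf H$ be a half-ball in the chart containing this path. Let $V\subset\mathbf H$ be the annulus formed by $s'$, $s$ and collars of $I_0,I_1$. Shrinking $\mathbf H$ shows that $X(s',s)$ is weakly equivalent to the subspace of surfaces that meet $\mathbf H$ in $V$. Lift the path of strips to a path of $\theta$-surfaces in $\mathbf H$, with fixed boundary, from $V$ to a surface $V'$ containing $s$. By fiber transport, the map to $X(s')$ has the same kernel as the map $j'\colon W\mapsto(W\setminus V)\cup V'$ to $X(s)$.

Cutting $V$ and $V'$ along $s$ gives two discs with the same boundary in a ball of dimension $d\geq5$. They are isotopic relative to the boundary \cite{Hae}. After the isotopy their $\theta$-structures differ by an element $u\in\pi_2(F)$, which we may concentrate near a point of $\delta$. Inserting $u$ in the collar is a self-equivalence of $X(s)$, and $j'$ is homotopic to the inclusion followed by this equivalence. This proves (ii).
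\end{proof}

\begin{theorem}\label{crit}
If \eqref{hyp} holds, then $H_i(X,X(s))=0$ whenever $n\geq\Lambda(i-1)+c+1$.
\end{theorem}
\begin{proof}
We induct on $i$, for all bands at once. The vanishing then also holds for unions of components of $X$.

Restriction to the strips makes $(K_p(X),K_p(X(s)))$ a pair of fibrations. The two bases are weakly equivalent and path-connected, because spaces of embedded half-balls are contractible and each strip lies in the standard component. The fiber over a standard system $\sigma$ is $(X(\sigma),X(\sigma,s))$. This is a pair of the same kind in the complement of $\sigma$, with $n$ lowered by $p+1$.

We claim that
\begin{equation}\label{onto}
H_i(X(s_1),X(s_1,s))\longrightarrow H_i(X,X(s))
\end{equation}
is surjective for a standard strip $s_1$, even under the weaker assumption $n\geq\Lambda(i-1)+c$. By Proposition~\ref{conn}, the relative $H_i$ of the resolutions surjects onto the target. For $p\geq1$ we have $\Lambda p\geq p+2$, and hence
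\[n-p-1\geq\Lambda(i-p-1)+c+1.\]
By induction and the Serre spectral sequence, the pair of $p$-simplices has no homology in degrees $\leq i-p$. So the pair of $0$-simplices surjects. Its fiber has no homology below degree $i$ by induction, so that fiber surjects as well. This proves the claim.

Under the assumption of the theorem, the claim also applies to the source of \eqref{onto}, with a strip $s_2$ between $s_1$ and $s$. Thus every class comes from some $x\in H_i(X(s_1,s_2),X(s_1,s_2,s))$. The class $\partial x$ dies in $X(s_1,s_2)$. By Lemma~\ref{triv}(ii), applied in the complement of $s_1$, it dies in $X(s_1,s)$. So the image of $x$ in the source of \eqref{onto} comes from $H_i(X(s_1))$. By Lemma~\ref{triv}(i) it maps to zero.
\end{proof}

\section{Capping off Boundary Components}\label{s:cap}
\begin{proposition}\label{cap}
If Theorem~\ref{A} holds for bands, then it holds for discs.
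\end{proposition}
\begin{proof}
Let the disc $P$ cap the circle $\delta_1$. Suppose first that some band $Q$, with outgoing boundary $\delta$, has a cocore joining $\delta_1$ to another circle. Then $Q$ followed by $P$ is a concordance. In codimension at least three it is isotopic to the trace of an isotopy \cite{Hud}, so it induces a weak equivalence. The claim for $P$ follows from the one for $Q$.

In general we follow \cite{CRW,K} and create further boundary circles. Take a boundary chart near $\delta_1$ whose product with $[0,1]$ misses $P$. In the definition of a strip, replace $D_t$ by a segment normal to $\partial M$, and $\Sigma_t$ by a small disc transverse to it at its inner end. Obtain the standard $\theta$-structure on this disc by lifting along a path from $\delta_1$. Use these objects to resolve the source and the target.

Since $B$ is path-connected, general position shows that every surface contains such an object, preceding and avoiding any finitely many given ones. So all the complexes $N(\sigma)$ in the proof of Proposition~\ref{conn} are contractible, and both augmentations are weak equivalences. Extending the segments through the collar gives a map of resolutions. On $p$-simplices it is a map of fibrations over equivalent connected bases. On fibers it caps $\delta_1$ in the presence of $p+1$ new circles, and a band $Q$ as above exists by the choice of $\theta$-structures. The first case and the two spectral sequences finish the proof.
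\end{proof}

\section{Tangential Structures with Simply-Connected Total Space}\label{s:wind}
If $G=1$, then $\Gamma=\Z/r$ for some $r\geq0$. The labels are then the winding numbers modulo $r$ of a framing of $W$ \cite{HJ}, and full means nonseparating.

\subsection{Admissible Curves}
In this subsection $w$ is either such a winding number function or a class in $H^1(W;\Z/r)$. A nonseparating curve $c$ is \emph{admissible} if $w(c)=0$. In both cases a Dehn twist about $c$ changes $w(c')$ by $\langle c',c\rangle w(c)$. By the Euclidean algorithm, every one-holed torus therefore contains an admissible curve.

Connectivity of graphs of admissible curves is known in higher genus, see \cite{CS}. We need it in genus two. The proof uses level sets as in \cite{HM} and the surgery of \cite{PS}.

\begin{lemma}\label{two}
On $W=\Sigma_{2,1}$, the complex of nonseparating systems of admissible curves is connected.
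\end{lemma}
\begin{proof}
Two admissible curves that meet at most once lie in the same component. Indeed, either they span an edge, or their complement contains a one-holed torus and hence a common neighbor.

We may assume $r=0$. To see this, note that each admissible curve is admissible for some integral lift of $w$. Any two lifts are joined by a chain in which consecutive ones differ by $r$ times the intersection number with a nonseparating curve. Two such consecutive lifts share an admissible curve in the complement of that curve.

If $w$ is the zero cohomology class, the statement is classical. Otherwise we will give a path-connected space $\mathcal V$, and a relation ``$c$ belongs to $\xi$'' between admissible curves and points $\xi\in\mathcal V$, with the following properties. The relation is open in $\xi$. Every curve belongs to some $\xi$. The curves belonging to a given $\xi$ form a non-empty subset of one component. These properties imply the lemma.

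For a non-zero cohomology class, let $\mathcal V$ consist of the smooth maps $W\to S^1$ which represent $w$ and are constant on $\partial W$. The curves belonging to $\xi$ are the nonseparating components of regular level sets. They exist because $w\neq0$, and they are pairwise disjoint. The other two properties are clear.

For a winding number function, cap $W$ by a disc with center $x_0$. Let $\mathcal V$ consist of the vector fields which represent the framing away from $x_0$ and equal the saddle $\bar\zeta^{\,2}$ on the disc. Call a curve avoiding $x_0$ \emph{positive} if its tangent has positive inner product with $\xi$ everywhere. The curves belonging to $\xi$ are the positive simple closed curves. They have winding number zero, so they are nonseparating, since a separating curve has odd winding number. Positivity is an open condition, and every admissible curve is an orbit of some $\xi$.

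Only three orbits converge to $x_0$. Any other non-constant orbit returns repeatedly to a flow box, where it can be closed up to a positive curve. Rounding a corner preserves positivity, so a minimal subloop gives a positive simple curve.

Finally let $c,c'$ be transverse positive simple curves meeting at least twice. Follow $c'$ from one intersection point to the next, and then follow $c$ forwards back to the start. After rounding and perturbing, this is a positive simple curve which meets $c$ at most once and meets $c'$ less often than $c$ does. By induction $c$ and $c'$ lie in one component.
\end{proof}

Fix a boundary interval $J$. Let $P(W)$ be the poset of isotopy classes of subsurfaces $V\cong\Sigma_{j,1}$, with $j\geq1$, that meet $\partial W$ in a subinterval of $J$. The next lemma is essentially the connectivity theorem for splitting complexes of \cite{GKRW}; compare \cite{Loo}. We include a proof.

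\begin{lemma}\label{split}
The poset $P(W)$ is $(g-2)$-connected. If $W=\Sigma_{g,1}$, then $P(W)\setminus\{W\}$ is $(g-3)$-connected.
\end{lemma}
\begin{proof}
Induct on $-\chi(W)$. If $W=\Sigma_{g,1}$ the first claim is clear. Otherwise put $k=g-2$, and choose $I_0,I_1$ on different boundary circles, away from $J$. For the second claim put $k=g-3$, with both intervals on the one circle.

Resolve by the complex in (H), with $U_\tau=P(W_\tau)$. Cutting along $p+1$ arcs lowers the genus by at most $p$ in the first case and at most $p+1$ in the second. So $U_\tau$ is $(k-p)$-connected for all $p\geq0$. For $V$ of genus $j$, the join $A_V*P(W)_{<V}$ has connectivity at least $(2(g-j)+\nu-3)+(j-3)+2\geq k-1$.
\end{proof}

Fix a boundary interval $K$, and mark $v$ boundary circles disjoint from it as \emph{holes}. Let $\mathcal A(W)$ be the complex of nonseparating systems consisting of admissible curves and of tethers from $K$ to distinct holes.

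\begin{proposition}\label{adm}
The complex $\mathcal A(W)$ is $\bigl(\lceil\frac{2g+v}{3}\rceil-2\bigr)$-connected.
\end{proposition}
\begin{proof}
Induct on $-\chi(W)$. If $v\geq g$, apply Lemma~\ref{ret} to the complex of tethers, using (T) and $v\geq(2g+v)/3$. The cases $\Sigma_{1,1}$ and $\Sigma_{2,1}$ were treated above.

In the remaining cases, resolve by the complex of flags $\tau=(V_0\subset\dots\subset V_p)$ in $P(W)\setminus\{W\}$, with $J$ disjoint from $K$ and the holes. Condition (a) follows from Lemma~\ref{split}. Here we use $g\geq(2g+v)/3$, and in the case of $\Sigma_{g,1}$ we use $g-1\geq\lceil2g/3\rceil$ for $g\geq3$. Take
\[U_\tau=\mathcal A(W\setminus V_p),\qquad U'_\tau=\mathcal A(V_0)*\mathcal A(V_1\setminus V_0)*\dots*\mathcal A(W\setminus V_p).\]
Connectivity plus two is additive under joins, and the ceiling function is subadditive. By induction every $U'_\tau$ has the claimed connectivity, which gives (b) and (c).
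\end{proof}

\subsection{Arcs with Prescribed Winding Number}
We now need more general marked surfaces. Let $W$ have winding numbers modulo $r$, an interval $I_0$, and a non-empty family $\Delta_1$ of further boundary intervals, so that arcs from $I_0$ to $\Delta_1$ have labels in $\Z/r$. Let $b$ be the number of boundary circles meeting $I_0\cup\Delta_1$, and put $\nu=\min(b,2)$. Mark as holes $v$ other boundary circles, each of winding number zero.

Let $Y(W)$ be the complex of nonseparating systems of arcs from $I_0$ to $\Delta_1$ with label $0$. When cutting along arcs we keep the first piece of $I_0$ and \emph{all} pieces of $\Delta_1$. When cutting along an admissible curve we mark both new circles as holes. The holes do not enter the definition of $Y(W)$. Their role is that sliding an arc over a hole changes its label by $\pm1$.

\begin{theorem}\label{wind}
The complex $Y(W)$ is $k$-connected if
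\[\mathrm{(I)}\quad 2g+\nu+v\geq3k+9\qquad\text{and}\qquad\mathrm{(II)}\quad 2g+b\geq2k+4.\]
\end{theorem}
\begin{proof}
Induct on $k\geq-1$.

\emph{Step 1: cutting along an arc.} If $b=1$, put $\Delta_1'=\Delta_1$. Otherwise let $\Delta_1'$ consist of the intervals of $\Delta_1$ which are not on the circle containing $I_0$. Resolve $Y(W)$ by the complex $A$ of all nonseparating systems of arcs from $I_0$ to $\Delta'_1$.

The complex $A_\sigma$ uses the last piece of $I_0$ and all pieces of $\Delta_1'$. Every new circle of $W_\sigma$ contains a piece of $I_0$. So for a $q$-simplex $\sigma$ the number $2g+b$ in (H) drops by at most $2(q+1)$, and (a) follows from (II).

Let $\tau$ be a $p$-simplex of $A$. Every new circle of $W_\tau$ contains a piece of $\Delta_1$, so $2g+b$ drops by exactly $p+1$. Moreover $2g+\nu$ drops by at most $2p+1$. If $b\geq2$, this holds because the first arc joins two circles, so that the genus drops by at most $p$. If $b=1$, it holds because $W_\tau$ has $b\leq p+2$. For $p\geq1$ these losses are at most $2p$ and $3p$ respectively, which gives (b).

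It remains to show that $Y(W_a)\subset Y(W)$ is $k$-null for every vertex $a$ of $A$. Let the integer $m$ represent the label of $a$, and induct on $|m|$. If $m=0$, then $a$ is a cone point.

\emph{Step 2: lowering $|m|$.} Sliding $a$ over a hole changes $m$ by $1$ or by $-1$, depending on the side of $a$ from which the hole is reached. Let $K\subset\partial W_a$ be the side of $a$ for which $|m|$ decreases. Consider surfaces $W'$ obtained from $W_a$ by cutting along admissible curves and satisfying
\begin{equation}\label{def}
2g+\nu+v\geq3k+8,\qquad 2g+b\geq2k+3.
\end{equation}
The surface $W_a$ is one of them. We show by induction on the genus of $W'$ that $Y(W')\subset Y(W)$ is $k$-null.

Cutting along a tether from $K$ lowers the two quantities in \eqref{def} by $1$ and $0$. Cutting along an admissible curve lowers them by $0$ and $2$.

If $v\geq k+2$, resolve $Y(W')$ by the complex of tethers. Then (a) holds by (T). For $p\geq1$ a $p$-simplex leaves (I) and (II) valid with $k-p$ in place of $k$, which gives (b).

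If $v\leq k+1$, resolve $Y(W')$ by $\mathcal A(W')$. Then (a) holds by Proposition~\ref{adm}, since $2g+v\geq3k+6$. In this case \eqref{def} gives $2g+b\geq2g+\nu\geq2k+7$. So (b) holds again, and cutting along a single admissible curve preserves \eqref{def}. For a vertex which is a curve, (c) therefore holds by induction on the genus.

In both cases it remains to check (c) for a tether $t$. Let $a'$ be the arc obtained by sliding $a$ along $t$ over the hole. It has the same ends as $a$. The region between $a$ and $a'$ is attached along $a$ to the rest of $W_{a'}$. Hence $a'$ is a vertex of $A$, and $Y(W'_t)\subset Y(W_{a'})$. The last complex is $k$-null in $Y(W)$ by induction on $|m|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $\Delta_1=\{I_1\}$ and $v=0$, and shift the labels so that $e=0$. Then Theorem~\ref{wind} says that $Y^e(W)$ is $k$-connected for $n(W)\geq3k+9$. By Lemma~\ref{YD}, \eqref{hyp} holds with $\Lambda=3$ and $c=9$. Theorem~\ref{crit} gives vanishing for $n\geq3i+7$, and $n\geq2g+2$. Discs are covered by Proposition~\ref{cap}.
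\end{proof}

\section{Tangential Structures with Non-trivial Fundamental Group}\label{s:groups}
Except in Proposition~\ref{lift}, all labels in this section lie in $G$, that is, $z=1$. Let $C(W)$ be the complex of full systems of closed curves with trivial label. Call $G$ \emph{$\Lambda$-good} if the complexes $C(W)$ form a $\Lambda$-good family as $W$ ranges over all $G$-labelled surfaces.

\subsection{From Curves to Arcs}
Cutting along a curve lowers $n$ by two, which is too much for Lemma~\ref{res}. We make up for this by letting arcs cross one of the curves.

\begin{lemma}\label{gain}
For $c\in\tau\in C(W)$ there is a complex $Y(\tau,c)$, decreasing in $\tau$, such that
\[Y^S(W_\tau)\subset Y(\tau,c)\subset Y^S(W_{\tau\setminus c})\]
and the first inclusion is null-homotopic. If $Y^S(W'')$ is $m$-connected for all $W''$ with $n(W'')=n(W_\tau)$ and $S\subset L(W'')$, then $Y(\tau,c)$ is $(m+1)$-connected.
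\end{lemma}
\begin{proof}
Write $W'=W_\tau$, and let $x,y$ be the two boundary circles coming from $c$. Their labels are trivial, so they can be capped. Let $Y^x$ consist of the systems of arcs in $W'$, with labels in $S$, which become full when $x$ is capped and parallel arcs are identified. Define $Y^y$ likewise. A region between two parallel arcs contains $x$ and not $y$, so it is joined to the rest of the surface across $c$. Hence $Y^x,Y^y\subset Y^S(W_{\tau\setminus c})$, and $Y^x\cap Y^y=Y^S(W')$.

Let $t_0$ be a tether from the final point of $I_0$ to $x$. Given a simplex of $Y^x$, take the arc which crosses $t_0$ nearest to $x$, and push that crossing over $x$. The new arc has the same label and fewer crossings, and it can be added to the simplex. By Hatcher's flow \cite[\S2]{HV}, $Y^x$ deformation retracts onto $Y^S(W'_{t_0})$. The same holds for $y$ and a tether $t_1$ from the final point of $I_1$.

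Consider arcs $a$ with label in $S$ which miss $\tau\setminus c$ and cross $c$ once, so that they consist of two such tethers $t_0,t_1$. These arcs exist, since pushing $y$ along loops changes the label by an arbitrary element of $H(W')=H(W)$. Define
\[Y(\tau,c)=Y^x\cup Y^y\cup\bigcup\nolimits_a\,a*Y^S(W'_a).\]

Fix one $a$. Flow $Y^x$ off $t_0$, and then flow off $t_1$ inside $Y^y$. This moves $Y^x$ into $Y^S(W'_a)$, which is coned off. So $Y^x$ is null-homotopic in $Y(\tau,c)$, and by symmetry so is $Y^y$. The inclusion of $Y^x\cup Y^y$ therefore factors up to homotopy through the suspension of $Y^S(W')$, which is $(m+1)$-connected. That inclusion is also $(m+1)$-connected, since the cones are attached along $m$-connected complexes. The lemma follows.
\end{proof}

\begin{proposition}\label{CY}
If $G$ is $\Lambda$-good, then so are $Y^S$ and $D^S$, with a constant independent of $S$.
\end{proposition}
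\begin{proof}
Induct on $k$ and resolve $Y^S(W)$ by $C(W)$. Order all isotopy classes of curves, and put $U'_\tau=Y(\tau,\min\tau)$. This decreases in $\tau$ by the inclusions in Lemma~\ref{gain}. For a $p$-simplex, $n(W_\tau)=n(W)-2(p+1)$. So by induction the lemma applies with $m=k-p-1$, and $U'_\tau$ is $(k-p)$-connected for all $p\geq0$. The claim for $D^S$ follows from Lemma~\ref{YD}.
\end{proof}

\begin{proposition}\label{lift}
If $G$ is $\Lambda$-good, then \eqref{hyp} holds for $\Gamma$-labelled surfaces, with a constant depending only on that of $G$.
\end{proposition}
\begin{proof}
Let $\bar e\in G$ be the image of $e$. The complexes $D^{\bar e}$ of the underlying $G$-labellings are $\Lambda$-good. For $\sigma\in D^{\bar e}(W)$, every arc in $V(\sigma)$ has its label in $e\langle z\rangle$. So $V(\sigma)$ carries winding numbers modulo the order of $z$.

Let $Z_\sigma$ be the complex of systems of arcs with label $e$ that are nonseparating in $V(\sigma)$. By Theorem~\ref{wind} it is $k$-connected if $|\sigma|\geq3k+9$. If $\sigma\in D^{\bar e}(W_\rho)$ and $\rho'\in Z_\sigma$, then $W_{\rho\cup\rho'}$ is connected and contains $W_{\rho\cup\sigma}$, so $\rho\cup\rho'$ is full. Proposition~\ref{base} now shows that $Y^e$ is $\Lambda$-good, and Lemma~\ref{YD} applies.
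\end{proof}

\subsection{Cyclic and Finite Groups}
Write $D^L(W)$ for the complex of all full disordered systems.

\begin{lemma}\label{DL}
If $G$ is finite or cyclic, then $D^L$ is $3$-good. One constant works for all cyclic groups.
\end{lemma}
\begin{proof}
Write each $\rho\in D(W)$ as $\sigma\cup\tau$, where $\sigma$ is the longest initial segment that is full in $W_\tau$. Call $\tau$ \emph{bad} if it arises in this way and is non-empty. Then $H(W_\tau)\neq H(W)$. By \eqref{full}, a face of $\rho$ which does not contain $\tau$ has a smaller bad part. So $D(W)$ is built from $D^L(W)$ by attaching $\tau*D^L(W_\tau)$ along $\partial\tau*D^L(W_\tau)$, for the bad $\tau$ in order of dimension.

Suppose that $D(W)$ is $k$-connected, and that $D^L(W_\tau)$ is $(k-p)$-connected for bad $p$-simplices with $p\geq1$. Then $D^L(W)$ becomes $k$-connected once the cones for the bad vertices are attached. Hence:
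\begin{itemize}
\item[($*$)] an inclusion $D^L(W)\subset Z$ is $k$-null if its restriction to $D^L(W_a)$ is $k$-null for every bad vertex $a$.
\end{itemize}
For finite $G$, (D) and induction on $|H(W)|$ now show that $D^L(W)$ is $k$-connected for $n\geq3k+4+|H(W)|$.

For cyclic $G$ we prove $k$-connectivity for $n\geq3k+7$, by induction on $k$. Since $p+2\leq3p$ for $p\geq1$, we may apply ($*$) to $W$ and then to $W_a$. So it suffices to show that $D^L(W'')\subset D^L(W)$ is $k$-null, where $W''$ is cut along a disordered pair $a,a'$. If $H(W'')$ is trivial, this follows from (D).

Otherwise $Q=H(W)/H(W'')$ is a finite cyclic group. It is generated by the labels $u,u'$ of loops dual to $a,a'$. The surface $V(a,a')$ is an annulus, and twisting $a$ about its core gives arcs $a_j$ homologous to $(1-j)a+ja'$. The image of $H(W_{a_j})$ in $Q$ is generated by $j(u+u')-u'$. Choosing $j$ modulo each prime dividing $|Q|$, we can make this element generate $Q$. Then $a_j$ is a full arc. For $\sigma\in D^L(W'')$ the same computation in $W_\sigma$ shows that $\sigma\cup a_j$ is full, so $a_j$ is a cone point.
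\end{proof}

\begin{proposition}\label{cyc}
Cyclic groups are $3$-good, with one constant for all of them.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{base} to $D^L$. Let $Z_\sigma$ be the complex of nonseparating systems of curves in $V(\sigma)$ with trivial label. Condition (i) is Proposition~\ref{adm} for a cohomology class, with $v=0$. Condition (ii) holds as in Proposition~\ref{lift}.
\end{proof}

\begin{proposition}\label{fin}
Finite groups are $3$-good.
\end{proposition}
\begin{proof}
We remove the allowed labels one at a time. We show that $D^S$ is $3$-good by induction on $|L(W)\setminus S|$, starting from Lemma~\ref{DL}. Let $S'=S\setminus\{u\}$ be non-empty. By Lemma~\ref{YD} it suffices to treat $Y^{S'}$, which we do by induction on $k$.

Resolve $Y^{S'}(W)$ by $D^S(W)$, and then resolve each $Y^{S'}(W_a)$ by $D^S(W_a)$. Condition (b) holds both times, since $p+2\leq3p$ for $p\geq1$. It remains to see that $Y^{S'}(W_{a,a'})$ is null-homotopic in $Y^{S'}(W)$ for each edge $\{a,a'\}$ of $D^S(W)$. If one of the two arcs has its label in $S'$, it is a cone point. Otherwise both have label $u$. Then the core $c$ of the annulus $V(a,a')$ has trivial label and is full. The inclusion factors through $Y^{S'}(W_c)$, so it is null-homotopic by Lemma~\ref{gain}.

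Thus $D^e$ is $3$-good. For $\sigma\in D^e(W)$ all loops in $V(\sigma)$ have trivial label. So we conclude as in Proposition~\ref{cyc}, with $D^e$ in place of $D^L$.
\end{proof}

\subsection{Extensions and the Main Theorems}
\begin{proposition}\label{ext}
If a normal subgroup $N\leq G$ and the quotient $G/N$ are $3$-good, then so is $G$. Its constant depends only on theirs.
\end{proposition}
\begin{proof}
By Proposition~\ref{CY}, the complexes $D^{\bar e}$ of the induced $G/N$-labellings are $3$-good. For $\sigma\in D^{\bar e}(W)$ all loops in $V(\sigma)$ have labels in $N$. So $Z_\sigma=C(V(\sigma))$ satisfies condition (i) of Proposition~\ref{base}. By \eqref{full}, these complexes lie in $C(W)$, increase with $\sigma$ and satisfy (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The complex $C(W)$ depends only on the homomorphism from $\pi_1(W)$ onto the finitely generated group $H(W)$. In an abelian group of finite rank, such a subgroup is a product of boundedly many cyclic groups. So abelian groups of finite rank are $3$-good by Propositions~\ref{cyc} and~\ref{ext}. The group $G$ is an iterated extension of such groups and a finite group, so it is $3$-good by Propositions~\ref{fin} and~\ref{ext}. Now apply Proposition~\ref{lift} and Theorem~\ref{crit}.
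\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(i)]
We adapt an argument of Putman. He shows that the complex $T(W)$ of disjoint embedded copies of $\Sigma_{h,1}$ is $\frac{g-2h-1}{h+1}$-connected for $g\geq h$ \cite{Put}. In each copy choose a one-holed torus with trivial labels, and a nonseparating curve in that torus. This defines a map $T(W)\to C(W)$ which takes $T(W_\sigma)$ into the star of $\sigma$. By Lemma~\ref{ret}, $G$ is $2(h+1)$-good. Apply Proposition~\ref{lift} and Theorem~\ref{crit}.
\end{proof}

\section{Necessity of the Hypotheses}\label{s:nec}
\begin{proof}[Proof of Theorem~\ref{C}(ii)]
Let $H\leq G$ be finitely generated. For large $g$, choose a surjection $\pi_1(\Sigma_{g,1})\to H$ which kills the boundary. Since $d\geq5$, the induced homomorphism to $\pi_1(M)=\pi_1(\Gr(TM))$ is realized by an embedding whose boundary is a small circle in $\partial M$. The surface has a one-dimensional spine, so there is a $\theta$-structure inducing the given surjection.

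Every boundary condition is the outgoing boundary of some trivial handle. By assumption we can therefore remove trivial handles until the genus is $g_0$. This does not change the image in $G$, so $H$ has $2g_0$ generators.

If $M=D^d$ and $B=\Gr(TM)\times BG$, then every homomorphism $\pi_1(\Sigma_{g_0+1,1})\to G$ is realized by a $\theta$-surface. That surface contains a trivial handle, so $h(G)\leq g_0+1$.
\end{proof}

\begin{remark}\label{source}
Let $M$ be simply-connected, so that $\pi_1(F)\to G$ is onto. Then the $\theta$-structure on a band can be chosen, with fixed outgoing boundary, to give the cocore any label in $G$. Suppose $G\neq1$. Take a surface of any genus with two boundary circles and with $H(W)=1$, and a band whose cocore joins the two circles and has a label outside $L(W)$. This band misses the component of $W$. So the assumption of \cite{K} that all bands are eventually bijective on $\pi_0$ forces $G=1$. By Theorem~\ref{A} it is equivalent to $G=1$.
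\end{remark}

\begin{remark}
The assumption $d\geq5$ is also needed. Livingston \cite{Liv} constructed surfaces of every positive genus in $S^4$ which are not connected sums of surfaces of lower genus. So for $M=D^4$ and $\theta$ the identity, adding a trivial handle is not surjective on $\pi_0$ for any $g\geq1$.
\end{remark}

\end{document}
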